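\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\title{The F\o lner Function Does Not Determine\\ the Return Probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

This paper compares two ways of measuring how amenable a finitely generated group is. One is geometric, the \emph{F\o lner function}. The other is probabilistic, the decay of the \emph{return probabilities} of random walks. We show that neither determines the other. In fact, for F\o lner functions above $\exp(t^4)$, Cheeger's inequalities are the only relation between the isoperimetric and the spectral profile of a group. The examples are lamplighter groups in which the lamps do not commute.

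Let $G$ be an amenable group with a finite generating set $S$. For $1\le p<\infty$, finitely supported $u:G\to\R$, and $t>0$, put
\begin{gather*}
\E_p(u)=\sum_{s\in S}\sum_{x\in G}|u(xs)-u(x)|^p,\\
V_p(t)=\min\big\{|\supp u| : u\ne0,\ t\,\E_p(u)\le\|u\|_p^p\big\},\qquad F_p=\log V_p .
\end{gather*}
For non-decreasing functions we write $f\preccurlyeq g$ if $f(t)\le Cg(Ct)$ for some $C$ and all large $t$, and $f\approx g$ if also $g\preccurlyeq f$. We write $f\asymp g$ if $f/g$ is eventually bounded above and below by positive constants. Up to $\approx$, the function $F_p$ does not depend on $S$.

The function $V_1$ is the F\o lner function. The function $V_2$ is the inverse of the spectral profile, and it governs the return probabilities $p^{(2n)}(e,e)$ of symmetric, finitely supported random walks (Lemma~\ref{lem:return}). Cheeger's inequalities read
\begin{equation}\label{eq:cheeger}
F_1(c\sqrt t)\le F_2(t)\le F_1(t).
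\end{equation}
Thus a group with F\o lner function $\exp(t^\alpha)$ has return probabilities between $\exp(-Cn^{\alpha/(\alpha+1)})$ and $\exp(-cn^{\alpha/(\alpha+2)})$.

For the lamplighter group $\Z_2\wr\Z^d$ one has $\alpha=d$ by {\sc Erschler}~\cite{Er03}, and the return probability is of the second type, see {\sc Pittet and Saloff-Coste}~\cite{PS02}. The left inequality in \eqref{eq:cheeger} is also sharp for polycyclic groups, for many other solvable groups and wreath products \cite{CGP,Er06,SZ}, and for the groups with prescribed F\o lner function of {\sc Brieussel and Zheng}~\cite{BZ}.

\medskip\noindent
\textbf{Question:} Does $F_2(t^2)\approx F_1(t)$ hold for every finitely generated amenable group? More generally, is the type of $F_p(t^p)$ independent of $p$?

\medskip
The question goes back to the work of {\sc Pittet and Saloff-Coste}~\cite{PS99} and {\sc Coulhon}~\cite{Co}; see also {\sc Bendikov, Pittet and Sauer}~\cite{BPS} and {\sc Saloff-Coste and Zheng}~\cite{SZ}. To our knowledge it has remained open. We answer it in the negative and describe which pairs $(F_1,F_2)$ occur.

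\subsection*{Overview}

\emph{Section~\ref{sec:prelim}} collects standard facts. In \emph{Sections~\ref{sec:lamps}} and \emph{\ref{sec:tori}} we build finite lamplighter groups with interacting lamps, and in \emph{Section~\ref{sec:diag}} we assemble them into infinite groups. The main results are deduced in \emph{Section~\ref{sec:return}}.

\begin{mainthm}\label{thm:A}
Let $f,g$ be non-decreasing functions on $[1,\infty)$ with $f(t)\ge t^3$, $g(t)\ge t^2$ and
\[
f(\sqrt t)\le g(t)\le f(t).
\]
Then there is a finitely generated group, an extension of a locally finite $5$-group by $\Z^4$, for which $F_1\approx f$ and $F_2\approx g$.
\end{mainthm}

No regularity of $f$ or $g$ is required. If $f(t)\ge t^4$, both growth conditions hold automatically, so that \eqref{eq:cheeger} is the only restriction. For exponents we can lower the threshold.

\begin{mainthm}\label{thm:B}
Let $\alpha\ge2$. A finitely generated amenable group with
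\[
F_1(t)=t^{\alpha+o(1)}\quad\text{and}\quad -\log p^{(2n)}(e,e)=n^{\gamma+o(1)}
\]
exists if and only if
\[
\frac{\alpha}{\alpha+2}\le\gamma\le\frac{\alpha}{\alpha+1}.
\]
If in addition $\alpha\ge3$ and $\gamma\ge2/3$, one can achieve $F_1(t)\asymp t^\alpha$ and $-\log p^{(2n)}(e,e)\asymp n^\gamma$.
\end{mainthm}

For instance, $\alpha=3$ and $\gamma=3/4$ give \emph{a group with the F\o lner function of $\Z_2\wr\Z^3$ and the return probabilities of $\Z_2\wr\Z^6$}.

Let $R_n$ be the number of points visited up to time $n$ by a random walk $(X_n)$ on $G$. The Switch-Walk-Switch walk on $\Z_2\wr G$ has return probabilities $q^{(n)}=\mathbb E[2^{-R_n}\mathbf 1_{\{X_n=e\}}]$. {\sc Sava}~\cite[Section 8.2]{Sa} asks how such asymptotics of the range can be found when the base graph has exponential growth. It turns out that the isoperimetry of the base graph does not suffice.

\begin{maincor}\label{cor:C}
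Let $\alpha\ge4$ and $1/\alpha\le\theta\le2/\alpha$. There is a finitely generated group $G$ with $F_1(t)\asymp t^\alpha$ and $-\log q^{(2n)}\asymp n/(\log n)^{\theta}$.
\end{maincor}

In \emph{Section~\ref{sec:lp}} we separate any two exponents $p$, and in \emph{Section~\ref{sec:solv}} we show that the answer is negative even for solvable groups.

\begin{mainthm}\label{thm:D}
For every integer $d\ge3$ there is a finitely generated amenable group for which $F_p\approx F_1$ for all $1\le p<d$, and the functions $F_p(t^p)$, $1\le p<d$, are pairwise inequivalent.
\end{mainthm}

\begin{mainthm}\label{thm:E}
There are a finitely generated solvable group of derived length at most $3$ and a sequence $t_j\to\infty$ such that $F_1(t_j)/F_2(t_j\log^3t_j)\to0$. In particular, $F_2(t^2)\not\approx F_1(t)$.
\end{mainthm}

\emph{Section~\ref{sec:open}} relates the problem to the rate of escape and lists what remains open.

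\paragraph{The Idea.} One usually pass from a F\o lner set to a test function by smoothing its boundary, as in the F\o lner couples of {\sc Coulhon, Grigor'yan and Pittet}~\cite{CGP}. We construct F\o lner sets that cannot be smoothed. Put lamps at the $N$ sites of a three-dimensional discrete torus, in such a way that any $N-1$ of them generate a small group, while all $N$ generate a huge group with a spectral gap. Forbidding one site gives a small set with boundary ratio of order $1/N$. But the lamplighter finds the forbidden site after about $N$ steps, not $N^2$, and we prove that no set of at most half the total size does better.

Several ingredients come from earlier work. Diagonal products are used to prescribe asymptotic invariants by {\sc Kassabov and Pak}~\cite{KP} and in \cite{BZ}. Our lamp groups are quotients of the Kac--Moody--Steinberg groups of {\sc Ershov and Jaikin-Zapirain}~\cite{EJ}, and are close to the groups of {\sc Kaufman and Oppenheim}~\cite{KO}. Their spectral gap is obtained by the angle method of \cite{DJ,EJ}. For commuting lamps, the link between the relaxation time and the hitting times of the base is studied by {\sc Peres and Revelle}~\cite{PR}.

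\section{Basic Facts and Preliminaries}\label{sec:prelim}

Throughout, $\Z_N=\Z/N\Z$. The letters $c,C$ denote positive constants that may change from line to line, and that never depend on the scale parameters $N,m,j,t,n$. The energy $\E_p$ is defined in the same way on any set with a right $G$-action. All norms refer to counting measure, and $\|\cdot\|=\|\cdot\|_2$.

\paragraph{Cheeger's Inequalities.} By the co-area formula, the minimum defining $V_1$ is attained at an indicator function. Since $\E_p(\mathbf 1_A)=\E_1(\mathbf 1_A)$, we have $F_p\le F_1$ for all $p$. The other half of \eqref{eq:cheeger} follows from $\E_1(u^2)\le2|S|^{1/2}\|u\|\,\E_2(u)^{1/2}$.

\begin{lemma}\label{lem:quot}
Let $\pi$ be an equivariant map from $G$ to a right $G$-set. For finitely supported $u$, let $\bar u(y)$ be the $\ell^p$-norm of $u$ on $\pi^{-1}(y)$. Then $\supp\bar u=\pi(\supp u)$, $\|\bar u\|_p=\|u\|_p$ and $\E_p(\bar u)\le\E_p(u)$. Moreover, for a direct product,
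\[
F_p^{G\times G'}\approx F_p^G+F_p^{G'}.
\]
\end{lemma}

\begin{proof}
Multiplication by $s$ maps $\pi^{-1}(y)$ bijectively onto $\pi^{-1}(ys)$, so the energy bound is the triangle inequality. For a product this gives the lower bound. The upper bound comes from functions $u\otimes u'$, for which the ratios $\E_p/\|\cdot\|_p^p$ add.
\end{proof}

\paragraph{Random Walks.} All random walks $(X_n)$ start at $e$ and have a symmetric, finitely supported law $\mu$ whose support generates $G$ and contains $e$. Let $P$ be the transition operator. Both $\langle(I-P)u,u\rangle$ and $\langle(I-P^2)u,u\rangle$ are comparable to $\E_2(u)$. The next lemma is standard, compare \cite{CGP,Wo}.

\begin{lemma}\label{lem:return}
For all $n$ and all large $t$,
\[
e^{-F_2(t)-Cn/t}\le p^{(2n)}(e,e)\le2e^{-F_2(t)}+e^{-cn/t}.
\]
\end{lemma}

\begin{proof}
Let $V=V_2(t)$ be attained at $u$, with $\|u\|=1$ and support $A$. Put $P_A=\mathbf 1_AP\mathbf 1_A$. Then $\operatorname{tr}P_A^{2n}\ge\langle Pu,u\rangle^{2n}\ge e^{-Cn/t}$. By translation invariance,
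\begin{equation}\label{eq:confine}
\mathbb P[X_{2n}=e,\ R_{2n}\le V]\ge V^{-1}e^{-Cn/t}.
\end{equation}

For the upper bound let $u_n=p^{(n)}(e,\cdot)$ and $z_n=\|u_n\|^2-2/V$. The function $(u_n-1/V)_+$ is supported on fewer than $V$ points, and its squared norm is at least $z_n$. Hence $\E_2(u_n)\ge z_n/t$, so that $z_{n+1}\le(1-c/t)z_n$. Finally, $\|u_n\|^2=p^{(2n)}(e,e)$.
\end{proof}

\section{Groups of Interacting Lamps}\label{sec:lamps}

Let $N\ge3$ and $m\ge1$. Consider the associative $\F_5$-algebra with basis $1$ and $\pi_{i,l}$, where $i\in\Z_N$ and $1\le l\le m$, and with multiplication
\[
\pi_{i,l}\,\pi_{i',l'}=\begin{cases}\pi_{i,l+l'},&\text{if }i'=i+l\text{ and }l+l'\le m,\\0,&\text{otherwise}.\end{cases}
\]
One should think of $\pi_{i,l}$ as the path of length $l$ from $i$ on an oriented $N$-cycle.

\begin{definition}
The \emph{lamp group} $L=L(N,m)$ is the group generated by the units $a_i=1+\pi_{i,1}$, $i\in\Z_N$.
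\end{definition}

Each $a_i$ has order $5$, and $a_i$ commutes with $a_j$ unless $j=i\pm1$. The shift $a_i\mapsto a_{i+1}$ extends to an automorphism of $L$.

\begin{lemma}\label{lem:size}
The group $L$ is a $5$-group with $5^{Nm/2}\le|L|\le5^{Nm}$. If a proper subset $E\subset\Z_N$ contains at most $k$ consecutive residues, then $|\langle a_i:i\in E\rangle|\le5^{Nk}$.
\end{lemma}

\begin{proof}
The group $L$ lies in the group $1+\operatorname{span}\{\pi_{i,l}\}$ of order $5^{Nm}$. Products of the $a_i$ with $i\in E$ involve only paths of length at most $k$.

For the lower bound, we claim that $1+\pi_{i,l}\in L$ whenever $N\nmid l$. For $l\ge2$ write $l=l_1+l_2$ with $l_2\in\{1,2\}$ and $N\nmid l_1$. Then $x=\pi_{i,l_1}$ and $y=\pi_{i+l_1,l_2}$ satisfy $x^2=y^2=yx=0$, and so
\[
(1+x)(1+y)(1-x)(1-y)=1+xy=1+\pi_{i,l}.
\]
The claim follows by induction. Hence in the filtration of $L$ by path length, the $l$-th quotient has order $5^N$ for at least $m/2$ values of $l$.
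\end{proof}

Let $Q_i$ be the orthogonal projection in $\ell^2(L)$ onto the orthogonal complement of the functions invariant under right multiplication by $a_i$. Put $\Delta=\sum_iQ_i$. Nontrivial fifth roots of unity have distance more than $1$ from $1$, and therefore
\begin{equation}\label{eq:Q}
\|Q_iw\|\le\|w(\,\cdot\,a_i)-w\|.
\end{equation}

\begin{lemma}\label{lem:angle}
On functions of mean zero we have $\Delta\ge1/10$, for all $N$ and $m$.
\end{lemma}

\begin{proof}
The group $\langle a_i,a_{i+1}\rangle$ is a quotient of the Heisenberg group over $\F_5$. In a one-dimensional representation, $Q_i+Q_{i+1}$ equals $0$, $1$ or $2$. Every other irreducible unitary representation has dimension $5$, with $a_i$ acting as a cyclic shift and $a_{i+1}$ as a diagonal matrix with distinct entries. The two fixed lines make an angle with cosine $\kappa=5^{-1/2}$, so the eigenvalues of $Q_i+Q_{i+1}$ are $1\pm\kappa$ and $2$.

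In every unitary representation we thus have $(Q_i+Q_{i+1})^2\ge(1-\kappa)(Q_i+Q_{i+1})$, that is,
\[
Q_iQ_{i+1}+Q_{i+1}Q_i\ge-\kappa(Q_i+Q_{i+1}).
\]
All other pairs $Q_i,Q_j$ commute, so their products are non-negative. Summing, we obtain $\Delta^2\ge(1-2\kappa)\Delta$. Now $1-2\kappa>1/10$, and the kernel of $\Delta$ consists of the constants.
\end{proof}

\section{Lamplighter Random Walks over Finite Tori}\label{sec:tori}

\subsection{The Base Graph}

Fix $d\ge2$. Let $|x|$ be the maximum norm on $\Z^d$, let $B_r=\{x\in\Z^d:|x|\le r\}$, and let $|i|_N$ be the distance from $i$ to $0$ on the $N$-cycle. We identify $\Z_N$ with a $d$-dimensional torus so that arcs of the cycle are evenly spread over the torus.

\begin{lemma}\label{lem:torus}
For every large $M$ there are $N\in[cM,M]$ and a homomorphism $\varphi:\Z^d\to\Z_N$ with the following properties, where $D=N^{1/d}$.
\begin{enumerate}[(a)]
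\item $|\varphi(x)|_N\ge\max\{2,\,cN|x|^{-d}\}$ for $0<|x|\le cD$.
\item $\varphi(B_{CD})=\Z_N$.
\item For $\rho\ge1$, the complement of $\varphi(B_\rho)$ contains at most $CN/\rho^d$ consecutive residues.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_k=2^{k/(d+1)}$ for $1\le k\le d$. For $x\ne0$, the difference between $\sum\theta_kx_k$ and the nearest integer is a nonzero algebraic integer, whose other $d$ conjugates are $O(|x|)$. Its absolute value is therefore at least $c_0|x|^{-d}$.

By Dirichlet's theorem there are integers $1\le N\le M$ and $q_1,\dots,q_d$, without a common divisor, such that $|N\theta_k-q_k|\le2M^{-1/d}$. Then $\varphi(x)=\sum q_kx_k\bmod N$ is surjective, and
\[
|\varphi(x)|_N\ge c_0N|x|^{-d}-2d|x|M^{-1/d}.
\]
This gives (a). By the pigeonhole principle, $\ker\varphi$ has a nonzero point in $B_D$. For this point the same inequality gives $N\ge cM$.

Minkowski's second theorem (see \cite{Ca}) has the following consequence. If a symmetric box in $\R^k$ contains no nonzero point of a lattice, and its volume is at least $\delta$ times the covolume, then the lattice translates of its $C(\delta,k)$-fold dilate cover $\R^k$. Applied to $\ker\varphi$, this gives (b).

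For (c), apply it to the lattice $\{(x,l)\in\Z^{d+1}:\varphi(x)\equiv l\}$, of covolume $N$, and the box $|x|\le r$, $|l|\le\frac c2Nr^{-d}$, where $1\le r\le cD$. By (a) this box contains no nonzero lattice point. Hence every residue is within $CN/r^d$ of $\varphi(B_{Cr})$. This proves (c) when $\rho$ lies between a constant and a constant multiple of $D$. For smaller $\rho$ it is trivial, and for larger $\rho$ it follows by monotonicity and (b), after enlarging $C$.
\end{proof}

The \emph{torus} is the Cayley graph of $\Z_N$ with generators $q_1,\dots,q_d$. Its Laplacian has eigenvalues $\lambda_\chi=\sum_k|1-\chi(q_k)|^2$, where $\chi$ runs through the characters of $\Z_N$. Its Green kernel is
\[
\mathsf g(i)=\frac1N\sum_{\chi\ne1}\frac{\chi(i)}{\lambda_\chi},\qquad\text{so that}\quad|\mathsf g(i)|\le\mathsf g(0).
\]

\begin{lemma}\label{lem:green}
We have $\mathsf g(0)\le C\log N$ if $d=2$, and $\mathsf g(0)\le C$ if $d\ge3$.
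\end{lemma}

\begin{proof}
The characters $\chi\circ\varphi$ correspond to a subgroup of points $\xi\in(\R/\Z)^d$, and $\lambda_\chi\ge c|\xi|^2$. A nontrivial character takes a value with non-positive real part. So Lemma~\ref{lem:torus}(b) shows that these points are $c/D$-separated. Summing over dyadic shells, we get $\mathsf g(0)\le CN^{-1}\sum_{1\le2^l\le CD}2^{ld}D^24^{-l}$.
\end{proof}

\subsection{The Spectral Gap}

Let $\Gamma=L(N,m)\rtimes\Z_N$. Its elements are pairs $(y,i)$, where $y$ is the state of the lamps and $i$ is the position of the lamplighter. It is generated by a \emph{switch} $a$ and \emph{moves} $s_1,\dots,s_d$, with
\[
(y,i)\,a=(ya_i,i),\qquad(y,i)\,s_k=(y,i+q_k).
\]
Put $\tau(N)=N\log N$ if $d=2$, and $\tau(N)=N$ if $d\ge3$.

\begin{proposition}\label{prop:gap}
Suppose that $u:\Gamma\to\R$ has mean zero, or that $|\supp u|\le|\Gamma|/2$. Then
\[
\|u\|^2\le C\tau(N)\,\E_2(u),
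\]
where $C$ depends only on $d$.
\end{proposition}

\begin{proof}
In the second case, subtracting the mean loses at most half of $\|u\|^2$. So assume that $u$ has mean zero. Put
\[
u_i=u(\cdot,i)\in\ell^2(L),\qquad w=\frac1N\sum_iu_i,\qquad\D=\sum_{i,k}\|u_{i+q_k}-u_i\|^2.
\]
By \eqref{eq:Q}, we have $\E_2(u)\ge\D+\sum_i\|Q_iu_i\|^2$. Since $1/\lambda_\chi\le N\mathsf g(0)$ for $\chi\neq1$,
\begin{equation}\label{eq:split}
\|u\|^2=N\|w\|^2+\sum_i\|u_i-w\|^2\le N\|w\|^2+N\mathsf g(0)\,\D.
\end{equation}

It remains to bound $\|w\|$. As $w$ has mean zero, we may set $z_i=Q_i\Delta^{-1}w$. By Lemma~\ref{lem:angle},
\[
\sum_iz_i=w,\qquad\sum_i\|z_i\|^2=\langle\Delta^{-1}w,w\rangle\le10\|w\|^2.
\]
Unless $j=i\pm1$, the projections $Q_i$ and $Q_j$ commute, and then $\langle z_i,z_j\rangle\ge0$. Consequently
\[
\sum_{i,j}|\langle z_i,z_j\rangle|\le\Big\|\sum_iz_i\Big\|^2+4\sum_i|\langle z_i,z_{i+1}\rangle|\le41\|w\|^2.
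\]
Expanding in the characters of $\Z_N$ and applying the Cauchy--Schwarz inequality, we get
\[
\Big|\sum_i\langle z_i,u_i-w\rangle\Big|^2\le\D\sum_{i,j}\mathsf g(i-j)\langle z_i,z_j\rangle\le41\,\mathsf g(0)\,\D\,\|w\|^2.
\]
Since $z_i=Q_iz_i$, it follows that
\[
\|w\|^2=\sum_i\langle z_i,Q_iu_i\rangle-\sum_i\langle z_i,u_i-w\rangle\le\big(\sqrt{10}+\sqrt{41\mathsf g(0)}\big)\|w\|\,\E_2(u)^{1/2}.
\]
Insert this in \eqref{eq:split} and use Lemma~\ref{lem:green}.
\end{proof}

\section{Diagonal Products over Euclidean Lattices}\label{sec:diag}

\subsection{The Construction}\label{sec:constr}

Let $h$ be non-decreasing with $h(t)\ge t$. Let $M_1$ be a large power of $2$, and let $M_{j+1}$ be the least power of $2$ with $h(M_{j+1})\ge2h(M_j)$. For $T\ge M_1$ we then have
\begin{equation}\label{eq:scales}
\sum_{M_j\le T}h(M_j)\le2h(T),\qquad\max_{M_j\le T}h(M_j)\ge\tfrac12h(T/2).
\end{equation}

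For $d\ge2$, take $N_j\in[cM_j,M_j]$ and $\varphi_j$ from Lemma~\ref{lem:torus}. Each interval $[T,2T]$ contains $N_j$ for boundedly many $j$, so sums of powers of the $N_j$ can be estimated as geometric series. Put
\[
m_j=\lceil h(M_j)/N_j\rceil,\qquad L_j=L(N_j,m_j),\qquad\Gamma_j=L_j\rtimes\Z_{N_j}.
\]
By Lemma~\ref{lem:size}, $\log|L_j|\asymp h(M_j)$.

\begin{definition}\label{def:G}
Let $K\le\prod_jL_j$ be generated by the elements $a_x=(a_{\varphi_j(x)})_j$, $x\in\Z^d$. We define $G(d,h)=K\rtimes\Z^d$, with generators $a,s_1,\dots,s_d$ given by
\[
(y,x)\,a=(ya_x,x),\qquad(y,x)\,s_k=(y,x+\mathbf e_k).
\]
\end{definition}

Each $\Gamma_j$ is a quotient of $G(d,h)$. Lemma~\ref{lem:quot} and Proposition~\ref{prop:gap} give $V_2(C\tau(M_j))\ge|\Gamma_j|/2$. By \eqref{eq:scales},
\begin{equation}\label{eq:lower}
F_2(C\tau(T))\ge c\,h(T/2)\qquad\text{for }T\ge M_1.
\end{equation}

For finite $\Omega\subset\Z^d$ let $K_\Omega=\langle a_x:x\in\Omega\rangle$. By Lemma~\ref{lem:torus}(a) there is $C_0$ such that the lamps $a_{\varphi_j(x)}$, $x\in B_r$, commute whenever $N_j>C_0r^d$. For $\Omega\subset B_r$, the joint image of $K_\Omega$ in all these factors therefore has order at most $5^{|B_r|}$. Hence
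\begin{equation}\label{eq:KOmega}
\log|K_\Omega|\le Cr^d+\sum_{N_j\le C_0r^d}\log\big|\langle a_i:i\in\varphi_j(\Omega)\rangle\big|,
\end{equation}
where the $j$-th subgroup is taken in $L_j$. In particular, $K$ is a locally finite $5$-group, and $G(d,h)$ is amenable.

If $\psi:\Z^d\to\R$ has finite non-empty support $\Omega$, then $u(y,x)=\mathbf 1_{K_\Omega}(y)\psi(x)$ is invariant under the switch. Thus
\begin{equation}\label{eq:test}
t\,\E_p(\psi)\le\|\psi\|_p^p\quad\Longrightarrow\quad V_p(t)\le|\Omega|\,|K_\Omega|.
\end{equation}

\subsection{F\o lner Sets with Holes}

To make $K_\Omega$ small, we remove from a box a periodic array of holes for each torus of intermediate size.

\begin{lemma}\label{lem:holes}
Let $p\in\{1,2\}$ and $r\ge2$, and split $\{j:N_j\le C_0r^d\}$ into two sets $I$ and $J$. Suppose that the radii $\rho_j\ge1$, $j\in I$, satisfy
\[
\sum_{j\in I}\frac{(5\rho_j)^d}{N_j}\le\frac12,\qquad\frac1r+\sum_{j\in I}\Big(\frac{\rho_j^{d-p}}{N_j}\Big)^{1/p}\le\delta.
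\]
Then
\[
F_p(c\delta^{-p})\le C\Big(r^d+\sum_{j\in I}\frac{N_j^2}{\rho_j^d}+\sum_{j\in J}h(M_j)\Big).
\]
\end{lemma}

We call the three sums over $I$ the \emph{volume}, the \emph{energy} and the \emph{cost} of the holes.

\begin{proof}
Let $\psi_0(x)=(1-|x|/r)_+$, so that $\E_p(\psi_0)^{1/p}\le C\|\psi_0\|_p/r$. For $j\in I$ and $i\in\Z_{N_j}$ put
\[
\operatorname{dist}_j(i)=\min\{|x|:\varphi_j(x)=i\},\qquad\eta_j(i)=\min\{1,(\operatorname{dist}_j(i)/\rho_j-1)_+\}.
\]
The function $\eta_j$ vanishes on $\varphi_j(B_{\rho_j})$, differs from $1$ at no more than $(5\rho_j)^d$ points, and has $p$-energy at most $C\rho_j^{d-p}$ on the torus. Take independent uniform $\omega_j\in\Z_{N_j}$, and set
\[
\psi(x)=\psi_0(x)\prod_{j\in I}\eta_j(\varphi_j(x)+\omega_j).
\]
For each $x$ the product equals $1$ with probability at least $1/2$, so $\mathbb E\|\psi\|_p^p\ge\frac12\|\psi_0\|_p^p$.

Along an edge at $x$, the change of $\psi$ is at most the change of $\psi_0$ plus $\psi_0(x)$ times the sum of the changes of the $\eta_j$. Minkowski's inequality gives $\mathbb E\,\E_p(\psi)\le(C\delta)^p\|\psi_0\|_p^p$. Hence some choice of the $\omega_j$ gives $\psi\ne0$ with $\E_p(\psi)\le C\delta^p\|\psi\|_p^p$.

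Let $\Omega=\supp\psi$. For $j\in I$, the set $\varphi_j(\Omega)$ misses a translate of $\varphi_j(B_{\rho_j})$. By Lemmas~\ref{lem:torus}(c) and~\ref{lem:size}, the $j$-th term of \eqref{eq:KOmega} is at most $CN_j^2/\rho_j^d$. For $j\in J$ it is at most $Ch(M_j)$. Now apply \eqref{eq:test}.
\end{proof}

\begin{proposition}\label{prop:profiles}
The following hold for $G(d,h)$.
\begin{enumerate}[(a)]
\item If $d\ge3$, then $h\preccurlyeq F_2\le F_1\preccurlyeq h(t)+t^d$.
\item If $d=3$, then $F_2\preccurlyeq h(t)+t^2$.
\item If $d=2$, then $h(t/\log t)\preccurlyeq F_2\preccurlyeq h$ and $F_1\preccurlyeq h(t\log t)+t^2\log^3t$.
\end{enumerate}
\end{proposition}

\begin{proof}
The lower bounds are \eqref{eq:lower}. For the upper bounds, let $t$ be large and apply Lemma~\ref{lem:holes}. In each case the sum over $J$ is estimated by \eqref{eq:scales}.

(a) Take $p=1$, $r=t$ and $J=\{j:N_j\le t\}$. Since $d\ge3$, we can fix $\sigma$ with $1/(d-1)<\sigma<2/d$. For $j\in I$ put $y_j=N_j/t^d\le C_0$ and $\rho_j=\max\{1,\varepsilon ty_j^\sigma\}$, where $\varepsilon>0$ is a constant. Then
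\begin{align*}
\sum_I\rho_j^d/N_j&\le C/t+\varepsilon^d\sum_Iy_j^{\sigma d-1},\\
\sum_I\rho_j^{d-1}/N_j&\le C/t+\varepsilon^{d-1}t^{-1}\sum_Iy_j^{\sigma(d-1)-1},\\
\sum_IN_j^2/\rho_j^d&\le\varepsilon^{-d}t^d\sum_Iy_j^{2-\sigma d}.
\end{align*}
All three exponents of $y_j$ are positive, so the sums on the right are bounded. For small $\varepsilon$ the volume is at most $1/2$. The energy is $O(1/t)$ and the cost is $O(t^d)$.

(b) Take $p=2$, $r=\sqrt t$ and $I=\{j:t<N_j\le C_0t^{3/2}\}$. Put $y_j=N_j/t\in(1,C_0\sqrt t\,]$ and $\rho_j=y_j^{3/4}$. The volume is $125\,t^{-1}\sum y_j^{5/4}=O(t^{-3/8})$. The energy is $t^{-1/2}\sum y_j^{-1/8}=O(t^{-1/2})$. The cost is $t^2\sum y_j^{-1/4}=O(t^2)$.

(c) For $F_2$ take $r=\sqrt t$ and $I=\emptyset$. For $F_1$ take $r=t$, $J=\{j:N_j\le t\log t\}$ and $\rho_j=N_j/(t\log t)$. Since $|I|=O(\log t)$, the energy is $O(1/t)$ and the cost is $O(t^2\log^3t)$. The volume is $O(1/\log^2t)$.
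\end{proof}

\subsection{The One-Dimensional Case}

We also need groups for which the left inequality in \eqref{eq:cheeger} is sharp. Under a regularity assumption on $h$, such groups were constructed in \cite{BZ}. We give a variant of that construction. The lower bound follows the pattern of \cite{Er03}.

Keep the scales $M_j$. Put $N_j=3M_j$, let $\varphi_j:\Z\to\Z_{N_j}$ be the reduction map, and let
\[
L_j=(L_j')^{M_j},\qquad L_j'=L\big(3,\lceil h(M_j)/M_j\rceil\big).
\]
For $i\in\Z_{N_j}\cong\Z_3\times\Z_{M_j}$, let $a_i\in L_j$ be the generator $a_{i\bmod3}$ of the factor with index $i\bmod M_j$. The shift is again an automorphism, and $\log|L_j|\asymp h(M_j)$. Define $\Gamma_j$ and $G(1,h)$ as before.

\begin{proposition}\label{prop:dim1}
For $G(1,h)$ we have $F_1\approx h$ and $F_2(t)\approx h(\sqrt t)$.
\end{proposition}

\begin{proof}
The lamps in $B_r$ commute in $L_j$ when $M_j>2r$, so \eqref{eq:KOmega} holds with $d=1$. Using \eqref{eq:test} with $\psi(x)=(1-|x|/r)_+$, we get $F_2(t)\preccurlyeq h(\sqrt t)$. By \eqref{eq:cheeger} and \eqref{eq:scales}, it remains to show that $F_1(480N_j)\ge h(M_j)/2$.

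We drop the index $j$ and, by Lemma~\ref{lem:quot}, work in $\Gamma$. Let $A\subset\Gamma$ be non-empty with $\E_1(\mathbf 1_A)\le\varepsilon|A|/N$, where $\varepsilon=1/480$. Let $A'$ be its projection to $L$. Then $\E_1(\mathbf 1_A)\le\varepsilon|A'|$. So for all but at most $\varepsilon|A'|$ elements $y\in A'$, the whole cycle $\{y\}\times\Z_N$ lies in $A$. It follows that there are at most $2\varepsilon N|A'|$ \emph{exits}, that is, pairs $(y,i)$ with $y\in A'$ and $ya_i\notin A'$.

A \emph{line} is a coset of one of the $M$ factors $L'$. Call a line $\ell$ \emph{light} if $|\ell\cap A'|\le|L'|/2$. By Lemma~\ref{lem:angle} and \eqref{eq:Q}, there are at least $|\ell\cap A'|/40$ exits along a light line $\ell$. Therefore
\[
\sum_{\ell\text{ light}}|\ell\cap A'|\le80\varepsilon N|A'|=M|A'|/2.
\]
Let $Y=(Y_1,\dots,Y_M)$ be uniform on $A'$. On average, at least $M/2$ of the $M$ lines through $Y$ are not light. The chain rule for the Shannon entropy $H$ gives
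\[
\log|A|\ge H(Y)\ge\sum_kH\big(Y_k\mid(Y_l)_{l\ne k}\big)\ge\frac M2\log\frac{|L'|}2\ge\frac{h(M)}2.\qedhere
\]
\end{proof}

\section{Return Probability Asymptotics}\label{sec:return}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $G=G(3,g)\times G(1,f)$. By Proposition~\ref{prop:profiles}(a) and (b), the first factor has $F_2\approx g$ and $F_1\preccurlyeq g(t)+t^3\le2f(t)$. By Proposition~\ref{prop:dim1}, the second factor has $F_1\approx f$ and $F_2(t)\approx f(\sqrt t)\le g(t)$. Lemma~\ref{lem:quot} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Use Lemma~\ref{lem:return} with $t=n^{1/(1+\beta)}$. It turns an upper or a lower bound $t^{\beta+o(1)}$ for $F_2$ into the corresponding bound $n^{\beta/(1+\beta)+o(1)}$ for $-\log p^{(2n)}(e,e)$. Likewise, $F_2(t)\asymp t^\beta$ implies $-\log p^{(2n)}(e,e)\asymp n^{\beta/(1+\beta)}$. The necessity of the condition now follows from \eqref{eq:cheeger}.

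Conversely, let $\beta=\gamma/(1-\gamma)$, so that $1\le\alpha/2\le\beta\le\alpha$. By Propositions~\ref{prop:profiles}(c) and~\ref{prop:dim1}, the group $G(2,t^\beta)\times G(1,t^\alpha)$ has $F_1(t)=t^{\alpha+o(1)}$ and $F_2(t)=t^{\beta+o(1)}$. If $\alpha\ge3$ and $\gamma\ge2/3$, then $\beta\ge2$, and Theorem~\ref{thm:A} applies with $f(t)=t^\alpha$ and $g(t)=t^\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By Theorem~\ref{thm:A}, choose $G$ with $F_1(t)\asymp t^\alpha$ and $F_2(t)\asymp t^{1/\theta}$. For $t=c(\log n)^\theta$ we have $V_2(t)\le\sqrt n$. Then \eqref{eq:confine} gives $q^{(2n)}\ge2^{-\sqrt n}n^{-1/2}e^{-Cn/t}$.

For $t=C(\log n)^\theta$ we have $V_2(t)>n$. Hence $\|P_A\|\le1-c/t$ whenever $|A|\le n$. The set of visited points contains $e$ and is connected in a Cayley graph, and there are at most $C^v$ such sets with at most $v$ points. For $v\le n$ this yields
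\[
q^{(2n)}\le2^{-v}+C^ve^{-2cn/t}.
\]
Take for $v$ a small multiple of $n/t$.
\end{proof}

\section{The $\ell^p$-Profiles}\label{sec:lp}

For $p>2$ the spectral gap is not enough. Instead we use an action of $\Gamma$ that resembles the motion on an oriented tree.

\begin{lemma}\label{lem:lp}
Let $1\le p<d$, and let $\Gamma=L(N,m)\rtimes\Z_N$ be as in Section~\ref{sec:tori}. If $|\supp u|\le m$, then $\|u\|_p^p\le CN\E_p(u)$, where $C$ depends only on $p$ and $d$.
\end{lemma}

\begin{proof}
\emph{Step 1. A function $\phi$ on the torus with $p$-energy $\D$ has oscillation at most $C\D^{1/p}$.}

By Lemma~\ref{lem:torus}(a), the map $\varphi$ has bounded multiplicity on boxes of radius $O(D)$. So $\phi\circ\varphi$ has energy $O(\D)$ on such boxes. By the Poincar\'e inequality for boxes, its averages over two nested boxes with radii comparable to $\rho=O(D)$ differ by at most $C\rho^{1-d/p}\D^{1/p}$. We sum over dyadic $\rho$, using $p<d$. Every value on $B_{CD}$ is then within $O(\D^{1/p})$ of the average over $B_{2CD}$. Now apply Lemma~\ref{lem:torus}(b).

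\smallskip
\emph{Step 2. The tree.}
Norm and energy are additive over the connected components of $\supp u$. After a left translation we may therefore assume that $\supp u$ lies in the ball of radius $m-1$ about $e$.

Let $\F_5^{m+1}$ have basis $b_0,\dots,b_m$. Put $b_k\pi_{i,l}=b_{k+l}$ if $k\equiv i\pmod N$ and $k+l\le m$, and $b_k\pi_{i,l}=0$ otherwise. This defines a right action of $L$. The \emph{height} of a nonzero vector is the largest index of a nonzero coordinate. A generator $a_i^{\pm1}$ raises the height by at most one. Apply Lemma~\ref{lem:quot} to the map $(y,i)\mapsto(b_0y,i)$. We may then regard $u$ as a function of pairs $(v,i)$ with $v\neq0$, which vanishes when $v$ has height $m$.

If $v$ has height $k<m$, call $va_k,\dots,va_k^4$ its \emph{children}. They are distinct and have height $k+1$. A child determines its parent, which is the only vector of height $k$ in its $\langle a_k\rangle$-orbit.

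Put $w(v)=u(v,0)$. For a child $v'$ of $v$, compare the values of $u$ at $(v,0)$, $(v,k)$, $(v',k)$ and $(v',0)$. The first and the last difference are bounded by Step~1. The middle one is bounded by the differences along at most four switch edges. Each fibre and each edge is used a bounded number of times, so
\[
\sum_v\ \sum_{v'\text{ child of }v}|w(v)-w(v')|^p\le C\E_p(u).
\]
Every point of $\supp w$ has four children. By the triangle inequality, $4^{1/p}\|w\|_p\le\|w\|_p+C\E_p(u)^{1/p}$, and hence $\|w\|_p^p\le C\E_p(u)$. Step~1 finally gives $\|u\|_p^p\le CN(\|w\|_p^p+\E_p(u))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $h=2$ on $[1,2)$ and $h(t+1)=e^{h(t)}$, and take $G=G(d,h)$. The $M_j$ are then consecutive powers of $2$. By Lemmas~\ref{lem:quot} and~\ref{lem:lp}, for large $j$,
\[
F_p(CM_j)\ge\log m_j\ge h(M_j-1)-\log M_j\ge h(M_j/2).
\]
Together with Proposition~\ref{prop:profiles}(a), this gives $h\preccurlyeq F_p\le F_1\preccurlyeq h$ for $p<d$. The functions $h(t^p)$ are pairwise inequivalent.
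\end{proof}

\section{A Solvable Example}\label{sec:solv}

We now let the lamps commute, and add a second layer of lamps which records what the lamplighter sees.

Let $d=3$, take $N$ and $\varphi$ from Lemma~\ref{lem:torus}, and let $\Gamma=L(N,1)\rtimes\Z_N=\Z_5\wr\Z_N$. Put $m=\lceil N/\log N\rceil$. The \emph{view} of $(y,i)\in\Gamma$ is
\[
\sigma(y,i)=(i;\,y_i,\dots,y_{i+m-1})\in X=\Z_N\times\Z_5^m.
\]
The fibres of $\sigma$ are the left cosets of a subgroup, so $\Gamma$ acts on $X$. The group $\widehat\Gamma=\Z_2^X\rtimes\Gamma$ is solvable of derived length at most $3$. It is generated by $a,s_1,s_2,s_3$ and a second switch $b$, with
\[
(\zeta,\gamma)\,b=(\zeta+\delta_{\sigma(\gamma)},\gamma).
\]

\begin{lemma}\label{lem:solv}
If $u:\widehat\Gamma\to\R$ and $|\supp u|\le2^{|X|/2}$, then $\|u\|^2\le CN\E_2(u)$.
\end{lemma}

\begin{proof}
Let $u_\gamma=u(\cdot,\gamma)$, and let $w$ be the average of the $u_\gamma$ over $\gamma\in\Gamma$. Proposition~\ref{prop:gap}, applied for each $\zeta$, gives $\sum_\gamma\|u_\gamma-w\|^2\le CN\E_2(u)$.

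Let $\partial_\xi$ be the difference operator in the coordinate $\xi\in X$. The logarithmic Sobolev inequality of {\sc Gross}~\cite{Gr} states that $\operatorname{Ent}(w^2)\le\frac12\sum_\xi\mathbb E(\partial_\xi w)^2$ for the uniform measure on $\Z_2^X$. With Jensen's inequality it gives
\[
\sum_\xi\|\partial_\xi w\|^2\ge2\|w\|^2\log\frac{2^{|X|}}{|\supp w|}\ge|X|\,\|w\|^2\log2.
\]
All fibres of $\sigma$ have the same size. Therefore
\[
|\Gamma|\,\|w\|^2\log2\le\sum_\gamma\|\partial_{\sigma(\gamma)}w\|^2\le2\E_2(u)+8\sum_\gamma\|u_\gamma-w\|^2.
\]
Since $\|u\|^2=|\Gamma|\,\|w\|^2+\sum_\gamma\|u_\gamma-w\|^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Take a sequence of such groups $\widehat\Gamma_j$, with $N_j$ increasing so fast that
\[
\sum_{l<j}\log|\widehat\Gamma_l|\le N_j,\qquad|\varphi_l(x)|_{N_l}\ge m_l\quad\text{for }l>j,\ 0<|x|\le2N_j.
\]
This is possible by Lemma~\ref{lem:torus}(a), because $m_l/N_l\to0$. Form $G=K\rtimes\Z^3$ as in Definition~\ref{def:G}, where $K$ is now generated by the translates $a_x,b_x$ of both switches. It embeds in $\Z^3\times\prod_j\widehat\Gamma_j$, so its derived length is at most $3$. The implication \eqref{eq:test} holds with $K_\Omega=\langle a_x,b_x:x\in\Omega\rangle$.

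Fix a large $j$ and drop it from the notation. By Lemmas~\ref{lem:quot} and~\ref{lem:solv},
\begin{equation}\label{eq:solvlower}
F_2(CN)\ge cN5^m.
\end{equation}

Let $k=\lceil\log N\rceil$. Choose $E\subset\Z_N$ with $|E|\le C\log^2N$ that meets every arc of $m$ residues in at least $k$ points. Put $\Omega=B_N\setminus\varphi^{-1}(E)$. Averaging over the translates of $E$, we may assume that $\Omega\ne\emptyset$ and $\E_1(\mathbf 1_\Omega)\le C|\Omega|\log^2N/N$. We bound $|K_\Omega|$ factor by factor.
\begin{itemize}
\item In the $j$-th factor, the first-layer lamps on $E$ stay off. So at most $N5^{m-k}$ views occur, and the image has order at most $5^N2^{N5^{m-k}}$.
\item In the later factors, the subgroups $\langle a_x,b_x\rangle\cong\Z_2\wr\Z_5$ with distinct $x\in B_N$ commute, since none of these sites is in view from another. The joint image is a quotient of $(\Z_2\wr\Z_5)^{B_N}$.
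\item The earlier factors have total order at most $e^N$.
\end{itemize}
With $t_j=cN/\log^2N$ we obtain $F_1(t_j)\le N5^{m-k}+CN^3=o(N5^m)$. Since $t_j\log^3t_j\ge CN$ for large $j$, the theorem follows from \eqref{eq:solvlower}.
\end{proof}

\section{Open Problems}\label{sec:open}

\paragraph{Rate of Escape.} Counterexamples must carry fast random walks. Let $\ell(n)$ be the expected word length of $X_n$. Inequalities of the following kind go back to {\sc Erschler}~\cite{Er06}; see {\sc Gournay}~\cite{Go} for related bounds.

\begin{proposition}
For every finitely generated amenable group, $V_2(cn)\le4V_1(4\ell(n))$.
\end{proposition}

\begin{proof}
Let $A$ attain $V_1(4\ell(n))$. Then $\|P^n\mathbf 1_A-\mathbf 1_A\|_1\le\ell(n)\E_1(\mathbf 1_A)\le|A|/4$. So $P^n\mathbf 1_A\ge1/2$ on at least half of $A$. The function $u=(P^n\mathbf 1_A-1/4)_+$ thus has $|\supp u|\le4|A|$ and $\|u\|^2\ge|A|/32$. By the spectral theorem, $\E_2(u)\le C\langle(I-P^2)P^{2n}\mathbf 1_A,\mathbf 1_A\rangle\le C|A|/n$.
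\end{proof}

Hence $F_2(t^2)\approx F_1(t)$ does hold when $\ell(n)\le C\sqrt n$. At the other extreme, $F_1\approx F_2\approx t^\alpha$ forces a positive rate of escape, and therefore a non-trivial Poisson boundary, by {\sc Varopoulos}~\cite{Va}.

\medskip\noindent
\textbf{Question 1:} Which pairs $(\alpha,\gamma)$ occur for $1\le\alpha<2$? In particular, does an exponential F\o lner function force $-\log p^{(2n)}(e,e)\asymp n^{1/3}$? Our holes need a base of dimension at least two, and give no information here.

\medskip\noindent
\textbf{Question 2:} Can $\gamma>\alpha/(\alpha+2)$ occur for a solvable group? Does $F_2(t^2)\approx F_1(t)$ fail for some finitely presented amenable group?

\begin{thebibliography}{99}\small

\bibitem{BPS} A.~Bendikov, Ch.~Pittet and R.~Sauer, \emph{Spectral distribution and $L^2$-isoperimetric profile of Laplace operators on groups}, Math. Ann. \textbf{354} (2012).

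\bibitem{BZ} J.~Brieussel and T.~Zheng, \emph{Speed of random walks, isoperimetry and compression of finitely generated groups}, Ann. of Math. \textbf{193} (2021).

\bibitem{Ca} J.~W.~S.~Cassels, \emph{An Introduction to Diophantine Approximation}, Cambridge University Press, 1957.

\bibitem{Co} T.~Coulhon, \emph{Random walks and geometry on infinite graphs}, in: Lecture Notes on Analysis in Metric Spaces (Trento, 1999), Scuola Normale Superiore, Pisa, 2000.

\bibitem{CGP} T.~Coulhon, A.~Grigor'yan and Ch.~Pittet, \emph{A geometric approach to on-diagonal heat kernel lower bounds on groups}, Ann. Inst. Fourier \textbf{51} (2001).

\bibitem{DJ} J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002).

\bibitem{Er03} A.~Erschler, \emph{On isoperimetric profiles of finitely generated groups}, Geom. Dedicata \textbf{100} (2003).

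\bibitem{Er06} A.~Erschler, \emph{Isoperimetry for wreath products of Markov chains and multiplicity of selfintersections of random walks}, Probab. Theory Related Fields \textbf{136} (2006).

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010).

\bibitem{Go} A.~Gournay, \emph{Entropy, isoperimetry and the total variation profile of random walks}, arXiv:2610.16834.

\bibitem{Gr} L.~Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. \textbf{97} (1975).

\bibitem{KP} M.~Kassabov and I.~Pak, \emph{Groups of oscillating intermediate growth}, Ann. of Math. \textbf{177} (2013).

\bibitem{KO} T.~Kaufman and I.~Oppenheim, \emph{Construction of new local spectral high dimensional expanders}, Proc. 50th ACM Symposium on Theory of Computing, 2018.

\bibitem{PR} Y.~Peres and D.~Revelle, \emph{Mixing times for random walks on finite lamplighter groups}, Electron. J. Probab. \textbf{9} (2004).

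\bibitem{PS99} Ch.~Pittet and L.~Saloff-Coste, \emph{Amenable groups, isoperimetric profiles and random walks}, in: Geometric Group Theory Down Under, de Gruyter, 1999.

\bibitem{PS02} Ch.~Pittet and L.~Saloff-Coste, \emph{On random walks on wreath products}, Ann. Probab. \textbf{30} (2002).

\bibitem{SZ} L.~Saloff-Coste and T.~Zheng, \emph{Random walks and isoperimetric profiles under moment conditions}, Ann. Probab. \textbf{44} (2016).

\bibitem{Sa} E.~Sava, \emph{Lamplighter Random Walks and Entropy-Sensitivity of Languages}, PhD thesis, Graz University of Technology, 2010.

\bibitem{Va} N.~Th.~Varopoulos, \emph{Long range estimates for Markov chains}, Bull. Sci. Math. \textbf{109} (1985).

\bibitem{Wo} W.~Woess, \emph{Random Walks on Infinite Graphs and Groups}, Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
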